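\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,titlesec}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{1em}{}
\titleformat{\subsubsection}[runin]{\normalfont\bfseries}{\thesubsubsection}{0em}{}
\renewcommand{\thesubsubsection}{(\thesubsection.\arabic{subsubsection})}
\setlist[enumerate]{label=\upshape(\alph*)}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}

\newcommand{\IZ}{\mathbb Z}\newcommand{\IQ}{\mathbb Q}\newcommand{\IR}{\mathbb R}
\newcommand{\IC}{\mathbb C}\newcommand{\IA}{\mathbb A}\newcommand{\IM}{\mathbb M}
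\newcommand{\ID}{\mathbb D}\newcommand{\sC}{\mathcal C}\newcommand{\sD}{\mathcal D}
\newcommand{\sM}{\mathcal M}\newcommand{\sO}{\mathcal O}\newcommand{\sS}{\mathcal S}
\newcommand{\sX}{\mathcal X}\newcommand{\sY}{\mathcal Y}\newcommand{\fM}{\mathfrak M}
\newcommand{\shS}{\mathscr S}\newcommand{\HH}{\mathrm H}
\newcommand{\tN}{\widetilde N}\newcommand{\tH}{\widetilde H}\newcommand{\tL}{\widetilde\Lambda}
\newcommand{\Zp}{\widehat{\IZ}^p}\newcommand{\HKn}{\mathrm{K3}^{[n]}}
\newcommand{\NS}{\mathrm{NS}}\newcommand{\cris}{\mathrm{cris}}\newcommand{\dR}{\mathrm{dR}}
\newcommand{\disc}{\mathrm{disc}}\newcommand{\gr}{\mathrm{gr}}\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\Spec}{\operatorname{Spec}}\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}\newcommand{\sto}{\stackrel{\sim}{\to}}

\title{\large\textbf{The Crystalline Torelli Theorem for Supersingular Reductions\\ of $\HKn$-type in Odd Characteristic}}
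\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a crystalline Torelli theorem for supersingular smooth reductions of $\HKn$-type varieties in every odd characteristic $p$ and every dimension. It assumes nothing about Hodge numbers, and its criterion is one of linear algebra. A hypothesis on $\HH^2_\cris$ is needed only when $p^2$ divides $n-1$. We also determine the periods and ample cones which occur, show that all these varieties are moduli spaces of twisted vector bundles on K3 surfaces, and give a criterion for good supersingular reduction.
\end{abstract}

\tableofcontents

\section{Introduction}
A projective hyperk\"ahler manifold is of \textit{$\HKn$-type} if it deforms to the Hilbert scheme of $n$ points on a K3 surface. Over $\IC$ these varieties are classified by linear algebra: one knows which periods occur, what the ample cones are, and which isometries come from isomorphisms. In characteristic $p\ge5$, Ogus \cite{Og1,Og2} found such a classification for supersingular K3 surfaces, and Bragg and Lieblich \cite{BL} extended it to $p=3$. Our aim is to obtain one for $n\ge2$.

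The closest earlier result is Yang's crystalline Torelli theorem \cite[Thm~4]{Ya}. It requires $p>n+1$, and it concerns varieties which lift together with a primitive polarization and have the Hodge numbers of their lifts. Unless $n-1$ is $1$ or a prime power, its criterion also asks for a connected polarized family which contains both varieties and realizes the given isometry along an \'etale path. We dispense with the bound on $p$, with both conditions on the lift, and with the family. Let $k$ be algebraically closed of characteristic $p>2$, let $W=W(k)$, and let $n\ge2$.

\begin{defn}
A \emph{lifting} of a variety $X/k$ is a smooth projective scheme over the ring of integers of a finite extension of $W[1/p]$, with special fiber $X$ and geometric generic fiber of $\HKn$-type. If a lifting exists, $X$ is a \emph{reduction of $\HKn$-type}. It is \emph{supersingular} if all slopes of $\HH^2_\cris(X/W)$ equal $1$.
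\end{defn}

Write $\NS(X)$ for the N\'eron--Severi group modulo torsion, and $H(X)$ for $\HH^2_\cris(X/W)$ modulo torsion. A lifting endows $H(X)[1/p]$ with a Beauville--Bogomolov form. The following condition is empty unless $p^2\mid n-1$:
\begin{equation}\tag{$*$}
\text{if $p^2\mid n-1$, then $\HH^2_\cris(X/W)$ is torsion-free with discriminant module $W/(2n-2)$.}
\end{equation}
Our main result is:

\begin{thm}\label{Torelli}
Let $p$ be any odd prime, and let $X,X'$ be supersingular reductions of $\HKn$-type satisfying $(*)$. Let $\psi:\NS(X)\sto\NS(X')$ preserve top intersection numbers and take some ample class to an ample class. Then $\psi=f^*$ for an isomorphism $f:X'\sto X$ if and only if
\begin{enumerate}[label=\upshape(\roman*)]
\item $\psi$ extends to an isomorphism of $W$-modules $H(X)\sto H(X')$, and
\item $\psi$ takes some gluing class of $X$ to a gluing class of $X'$.
\end{enumerate}
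If $n-1$ is $1$ or a prime power, then \textup{(ii)} follows from \textup{(i)}. If $p\nmid n-1$, then $X$ has just one gluing class up to sign, a generator of the prime-to-$p$ part $\IZ/(2n-2)$ of $\NS(X)^\vee/\NS(X)$.
\end{thm}

Gluing classes come from Markman's work \cite{Ma1}. For a complex variety $Y$ of $\HKn$-type, $\HH^2(Y,\IZ)$ is canonically the orthogonal complement of a vector $\pm v$ of square $2n-2$ in a unimodular lattice $\tL(Y)$. This singles out, up to sign, the generator $\delta$ of $\disc(\HH^2(Y,\IZ))$ for which $\delta+v/(2n-2)$ lies in $\tL(Y)$. A \textit{gluing class} of $X$ is the element of $\disc(\HH^2(X,\Zp(1)))\oplus\disc(H(X))$ obtained by specializing $\delta$ along a lifting; see \ref{defglue}. Condition (ii) cannot be omitted in general \ref{needed}.

The theorem is deduced from a classification, for which we need the analogue of $\tL(Y)$.

\begin{defn}\label{datum}
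A \emph{Mukai datum} $\sD=(\tN,\tH,v)$ consists of an even lattice $\tN$ of signature $(2,22)$ which is unimodular away from $p$, a vector $v\in\tN$ with $v^2=2n-2$, and a self-dual $W$-lattice $\tH\subset\tN\otimes W[1/p]$ such that, for $\varphi=1\otimes\sigma$, the sublattice $\tH\cap\varphi^{-1}\tH$ has colength one and $\tH^{\varphi=1}=\tN\otimes\IZ_p$. It is \emph{primitive} if $v$ is. In that case, let $N\subset\tN$ and $H\subset\tH$ be the orthogonal complements of $v$. A \emph{wall class} is a nonzero $b\in\tN$ with $b^2\ge-2$ and $|(b,v)|\le n-1$, and its \emph{wall} is $b^\perp\cap N_\IR$. A \emph{chamber} is a connected component of the complement of the walls in $\{x\in N_\IR:x^2>0\}$.
\end{defn}

\begin{thm}\label{class}
To each primitive Mukai datum $\sD$ and chamber $\sC$ there is attached a supersingular reduction $M(\sD,\sC)$ of $\HKn$-type. It is a moduli space of slope stable twisted vector bundles on a supersingular K3 surface, with $\NS_\IQ=N_\IQ$ and ample cone $\sC$.
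\begin{enumerate}
\item Every supersingular reduction $X$ of $\HKn$-type satisfying $(*)$ is isomorphic to some $M(\sD,\sC)$, with $\NS(X)=N$ and $H(X)=H$.
\item Unless $p=3$ and $9\mid n-1$, every $M=M(\sD,\sC)$ satisfies $(*)$, $\NS(M)=N$ and $H(M)=H$.
\end{enumerate}
\end{thm}

Part (b) is the surjectivity of the crystalline period map. Supersingular moduli spaces of sheaves were studied by Fu and Li \cite{FL}. Recently Fu, Huang and Li \cite{FHL} showed that, for $p>2n$ and under Yang's conditions on the lift, a supersingular $X$ has a lifting whose generic fiber is birational to a moduli space of twisted sheaves. Part (a) identifies $X$ itself.

A polarized $\HKn$-type variety $(Y,h)$ over a finite extension of $W[1/p]$ has a Mukai datum as soon as $\HH^2(Y,\IQ_p)$ is potentially crystalline with all slopes $1$; see \ref{disc}. The datum is automatically primitive if $p^2\nmid n-1$. The main step towards the theorems above is:

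\begin{thm}\label{good}
Suppose that $(Y,h)$ has a primitive Mukai datum $\sD$. Then, after a finite extension, $Y$ has a smooth projective model on which $h$ is ample if and only if $h$ lies in a chamber $\sC$ of $\sD$. The special fiber is then $M(\sD,\sC)$.
\end{thm}

Some cases remain open. We do not treat $p=2$. For $p^2\mid n-1$ we do not know whether $(*)$ is automatic, and we have not removed the exception in Thm~\ref{class}(b). For $p\mid n-1$ we show that the prime-to-$p$ part of a gluing class is unique up to sign, but not that it determines the sign of the $p$-part.

\paragraph{Sketch of Main Ideas} When $p$ is small, or the lifting is very ramified, we know nothing in advance about the deformation theory of $X$. So the lifting argument of \cite{Ya} is unavailable. We construct the expected special fiber instead, and prove that there is no other.

An isotropic vector $w\in\tN$ determines a twisted supersingular K3 surface, as in \cite{BL}. For suitable $w$ and a suitable polarization, all semistable sheaves with Mukai vector $v$ are slope stable bundles. This way of choosing $w$ is modeled on \cite{MYY} and \cite[\S7]{BM1}, although we use no stability conditions. The moduli space $M$ turns out to depend only on $(\sD,\sC)$.

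As in \cite{Ya}, we use the Kuga--Satake construction. It places $Y$ in a $p$-adic disc $Z$ of varieties with the same datum. Along infinitely many subschemes of codimension two in $Z$, these varieties are moduli spaces of sheaves and reduce to $M$. One cannot conclude by approximation, since the locus where the Picard number jumps is nowhere dense \cite{MaP}. Our substitute is a Bertini-type argument. If the deformation space of $M$ did not cover $Z$, then Grothendieck's connectedness theorem would force each of those subschemes to contain one of a few fixed subsets of small codimension. A general one does not. Hence the whole disc reduces to $M$, and the theorem of Matsusaka and Mumford identifies $X$ with $M$.

\paragraph{Organization of Paper} \S2 contains the lattice theory. In \S3 we attach data and discs to varieties in characteristic zero, and in \S4 we construct $M(\sD,\sC)$. The theorems are proved in \S5, and \S6 records some consequences.

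\paragraph{Notations and Conventions}
\begin{itemize}
\item $\sigma$ is the Frobenius of $W$, and $K_0=W[1/p]$. The letter $K$ denotes a finite extension of $K_0$, enlarged when necessary, and $V$ its ring of integers. The completion of $\bar K$ is $C$.
\item Each variety, lifting or datum is defined over a countable algebraically closed subfield of $k$. We may therefore assume that $k$ is countable, and we fix an isomorphism $\bar K\cong\IC$.
\item A \textit{root} is a vector of square $-2$, and $\disc(L)=L^\vee/L$. Hodge structures of K3 type are twisted to have weight $0$. On $\HH^2_\cris$ we put $\varphi=F/p$.
\item We use \cite[Thm~2]{MM} in the following form. An isomorphism between the generic fibers of two smooth polarized schemes over a discrete valuation ring extends, provided one special fiber is not ruled. Reductions of $\HKn$-type have trivial canonical bundle, so they are not ruled.
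\end{itemize}

\section{Lattices and Chambers}

\subsection{The Complex Theory} Consider pairs $(\tL,v)$, where $\tL$ is an even unimodular lattice of signature $(4,20)$ with a Hodge structure of K3 type, and $v$ is a primitive Hodge class of square $2n-2$. Define walls and chambers as in Def.~\ref{datum}, using the lattice of Hodge classes in place of $\tN$. The next statement combines the Torelli theorem and the surjectivity of the period map (\cite{Ve}, \cite[\S9]{Ma2}) with the description of the ample cone (\cite{BM2}, \cite[Thm~1]{BHT}, \cite{Mo}).

\begin{theorem}\label{complex}
The ample cone of a complex $\HKn$-type variety $Y$ is a chamber of $(\tL(Y),v)$. Every pair $(\tL,v)$ with a chamber arises in this way. A Hodge isometry $\tL(Y)\sto\tL(Y')$ which preserves $\HH^2$ and the ample cones is induced on $\HH^2$ by an isomorphism.
\end{theorem}

\subsection{Mukai Data} Let $\sD$ be a Mukai datum. Then $(\tH,p\varphi)$ is a supersingular K3 crystal in the sense of \cite{Og1}. There are a hyperbolic pair $e_+,e_-$ in $\tH$ and a self-dual lattice $H'$ orthogonal to it such that
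\[
\tH=We_+\oplus H'\oplus We_-,\qquad \varphi^{-1}\tH=Wp^{-1}e_+\oplus H'\oplus Wpe_-.
\]
Put $\tH^0=\tH\cap\varphi^{-1}\tH$ and $\gr^0\tH=\tH^0/(We_++p\tH)\cong H'/p$. The latter is a nondegenerate quadratic space, and $\tN\subset\tH^0$. We use the same notation for other K3 crystals. For a K3 surface $S$ one has $\gr^0\HH^2_\cris=\HH^1(S,\Omega^1)$.

\begin{lemma}\label{gr}
Suppose that a primitive vector $b\in\tN$ maps to zero in $\gr^0\tH$. Then $b^2$ has $p$-adic valuation one, and $b^\perp\cap\tH=(b^\perp\cap\tN)\otimes W$.
\end{lemma}
\begin{proof}
Write $b=\alpha e_++px+\alpha'pe_-$ with $x\in H'$. The vector $b/p$ is fixed by $\varphi$ and is not in $\tN\otimes\IZ_p$, so it lies in neither $\tH$ nor $\varphi^{-1}\tH$. Thus $\alpha$ and $\alpha'$ are units, and $b^2\equiv2\alpha\alpha'p \bmod p^2$. Also $b^\perp\cap\tH\subset\tH^0$, so this lattice is stable under $\varphi$. It is therefore spanned by its $\varphi$-invariants.
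\end{proof}

\subsubsection{}\label{glue} Let $\sD$ be primitive. There is a unique element
\[
\delta(\sD)\in\disc(N\otimes\Zp)\oplus\disc(H)
\]
such that $\delta(\sD)+v/(2n-2)$ lies in $(\tN\otimes\Zp)\oplus\tH$. Its two components generate the respective cyclic modules. The triple $(N,H,\delta(\sD))$ determines $\tN\otimes\Zp$ and $\tH$, and hence $\sD$. Changing the sign of $v$ changes that of $\delta(\sD)$.

\subsection{Isotropic Vectors} Fix a primitive datum $\sD$ and a chamber $\sC$. The letter $w$ always denotes a primitive isotropic vector of $\tN$ with $r:=-(v,w)>0$. Put $N_w=(w^\perp\cap\tN)/\IZ w$. There is a unique isometry
\begin{equation}\label{coord}
\tN_\IQ=\IQ\oplus N_{w,\IQ}\oplus\IQ,\qquad (\rho,c,s)^2=c^2-2\rho s,
\end{equation}
which induces the identity on $w^\perp/w$ and for which $w=(0,0,1)$ and $v=(r,0,(1-n)/r)$. It identifies $N_{w,\IR}$ with $w^\perp\cap N_\IR$. For $a\in w^\perp$, the image of $a$ in this space is $\xi_a=a+(a,v)w/r$.

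\begin{definition}
A class $\xi\in\sC\cap w^\perp$ is \textit{admissible} for $w$ if it is orthogonal to no root $e\in\tN$ with $(e,v)>0$ and $(e,w)\ge0$. A \textit{window} of $w$ is a connected component of the set of admissible classes. A pair $(w,a)$ with $a\in w^\perp\cap\tN$ is \textit{admissible} if $p\nmid a^2$ and $\xi_a$ is admissible for $w$.
\end{definition}

An admissible class is orthogonal to no root of $N_w$, since such a root has a lift $e$ with $(e,v)>0$.

\begin{lemma}\label{windows}
\begin{enumerate}
\item The admissible classes for $w$ form either the empty set or the complement in $\sC\cap w^\perp$ of a locally finite family of rational hyperplanes. The latter holds if $\IQ v+\IQ w$ contains no root.
\item The lines $\IQ w$ such that $\IQ v+\IQ w$ contains no root are dense in the product of the real and the $p$-adic projective quadric of $\tN$.
\item Let $L\subset N_\IQ$ have codimension two, and let $\Omega$ be a nonempty open subset of $\sC\cap L_\IR$. Then some rational class in $\Omega$ is admissible for some $w$.
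\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $e=(\rho,c,s)$ be a root with $(e,w)=-\rho\ge0$ and $(e,v)=\rho(n-1)/r-rs>0$. Then $s<0$, so $c^2=2\rho s-2\ge-2$. The vectors $c$ lie in a lattice. Hence the hyperplanes $c^\perp$ with $c\neq0$ are locally finite in the positive cone. Finally, $c=0$ means that $e\in\IQ v+\IQ w$.

(b) Choose a prime $\ell\nmid2p(n-1)$ modulo which $1-n$ is not a square. By weak approximation on the quadric we may add the condition $\ell\mid(v,w)$. Then $v$ and $w$ are independent modulo $\ell$. A root $xv+yw$ would have $x,y\in\IZ_\ell$ and $(2n-2)x^2\equiv-2\bmod\ell$, which is impossible.

(c) The group $G=\mathrm{SO}(\tN_\IR)^\circ$ acts transitively on the pairs formed by an isotropic line $l$ and a positive line in $l^\perp/l$. Fix a pair $(\IR w_0,\IR\xi_0)$ with $w_0\in\tN$ and $\xi_0$ orthogonal to no root of $N_{w_0}$. Its stabilizer contains a split one-parameter subgroup together with its expanding horospherical subgroup. Expanding translates of horospherical orbits equidistribute in the quotient of $G$ by a lattice \cite[Prop.~2.2.1]{KM}. So the orbit of our pair under $G\cap\mathrm O(\tN)$ is dense.

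Choose $\xi_\infty\in\Omega$ and a real isotropic line $l$ orthogonal to $\xi_\infty$ but not to $L$. Take $\gamma_j\in G\cap\mathrm O(\tN)$ with $\gamma_j(\IR w_0,\IR\xi_0)\to(l,\IR\xi_\infty)$, and put $w_j=\gamma_jw_0$. By transversality there are $\xi_j\in L\cap w_j^\perp$ tending to $\xi_\infty$. In the hyperbolic space of $N_{w_j}$, the distance from $\xi_j$ to $\gamma_j\xi_0$ tends to zero, while the distance from $\gamma_j\xi_0$ to the root hyperplanes is a positive constant. For large $j$, the class $\xi=\xi_j$ is thus in $\Omega$, and no root is orthogonal to both $\xi$ and $w_j$.

The lattice $\xi^\perp\subset\tN$ has signature $(1,22)$ and contains $v$. Choose the sign of $w_j$ so that $(v,w_j)<0$. In its orbit under the Weyl group of $\xi^\perp$, take $w$ with the positive integer $-(v,w)$ minimal. Let $e\in\xi^\perp$ be a root with $(e,v)>0$. Reflection in $e$ decreases $-(v,w)$ by $(e,w)(e,v)$, so $(e,w)\le0$. As $(e,w)\neq0$, the class $\xi$ is admissible for $w$.
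\end{proof}

\section{Shimura Varieties and Period Discs}

\subsection{Reduction of Hodge Structures}
\subsubsection{}\label{BKF} For a lattice $T$ in a potentially crystalline representation, let $\IM(T)$ be its Breuil--Kisin--Fargues module \cite[\S4]{BMS}. It is finite free over $\Ainf$, and the functor $\IM$ respects tensor products and duals. We have $\IM(T)\otimes W(C^\flat)=T\otimes W(C^\flat)$, and $\ID(T):=\IM(T)\otimes W$ is a lattice in $D_\cris(T)$. Since $\Ainf=\Ainf[1/p]\cap W(C^\flat)$,
\begin{equation}\label{cap}
\IM(T)=\IM(T)[1/p]\cap\bigl(T\otimes W(C^\flat)\bigr).
\end{equation}
For the same reason, a finite free submodule of $\IM(T)[1/p]$ with these two base changes equals $\IM(T)$. We put $\IM^0=\{x\in\IM:\varphi x\in\IM\}$.

Let $\sX/V$ be smooth and proper with special fiber $X$, and let $T=\HH^2(\sX_{\bar K},\IZ_p(1))$. If $\HH^2_\cris(X/W)$ is torsion-free, then it contains $\ID(T)$. Equality holds if $\HH^3_\cris(X/W)$ is torsion-free too \cite[Thm~14.5(iii)]{BMS}.

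\subsubsection{}\label{red} Let $\Lambda$ be a Hodge lattice of K3 type whose transcendental part $\Lambda^{\mathrm{tr}}$ has signature $(2,*)$. The Kuga--Satake variety of $\Lambda^{\mathrm{tr}}$ is defined over some $K$, and makes $\Lambda\otimes\widehat\IZ$ a Galois module. For K3 surfaces and $\HKn$-type varieties the Kuga--Satake correspondence is motivated \cite{An}, so it respects Galois actions and $p$-adic comparison isomorphisms.

Call $\Lambda$ \textit{supersingular} if $\Lambda\otimes\IQ_p$ is potentially crystalline with all slopes $0$. The kernel of $\mathrm{CSpin}\to\mathrm{SO}$ is the group of scalars, so this means that the Kuga--Satake variety has potentially good supersingular reduction. Let $\Lambda_0$ be the sum of the space of special quasi-endomorphisms of this reduction and the space of rational Hodge classes of $\Lambda$. The first summand is negative definite, and
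\[
\Lambda_0\otimes\IA_f^p=\Lambda\otimes\IA_f^p,\qquad \Lambda_0\otimes K_0=D_\cris(\Lambda\otimes\IQ_p);
\]
see \cite[\S7]{HP} or \cite[Prop.~3.2.3]{Ya}. Adding a negative definite space of Hodge classes to $\Lambda^{\mathrm{tr}}$ adds the same space to the special quasi-endomorphisms \cite[\S7]{MP2}. So $\Lambda_0$ can be computed on any spinor Shimura variety which contains the period.

Write $\IM(\Lambda),\ID(\Lambda)$ for the modules attached to $\Lambda\otimes\IZ_p$. The \textit{reduction} of $\Lambda$ is the pair
\[
\bigl(\Lambda_0\cap(\Lambda\otimes\Zp)\cap\ID(\Lambda),\ \ID(\Lambda)\bigr).
\]
Its first member contains the Hodge classes of $\Lambda$, by (\ref{cap}). Let $\sS/V$ be a K3 surface with a quasi-polarization of degree prime to $p$ and supersingular special fiber $S$. Then the reduction of $\HH^2(\sS_\IC,\IZ(1))$ is $(\NS(S),\HH^2_\cris(S/W))$, by \cite[Thm~5.17]{MP1} and \ref{BKF}.

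\subsection{Period Discs}
\subsubsection{}\label{disc} Let $(Y,h)$ be a polarized $\HKn$-type variety over $\bar K$ with $\tL=\tL(Y)$ supersingular, and put $P=\IQ v+\IQ h$. Choose an integer $d>0$ such that $-d$ is a square in $\IZ_p^\times$. Let $P'$ be $P$ with its form multiplied by $-d$. The space $L^\sharp=P^\perp\oplus P'$ has signature $(2,22)$. A choice of $\sqrt{-d}$ identifies $L^\sharp\otimes\IQ_p$ with $\tL\otimes\IQ_p$, and so gives $L^\sharp$ a self-dual lattice at $p$.

Let $\shS$ be the canonical integral model of the spinor Shimura variety of $L^\sharp$, with this hyperspecial level at $p$ and a small level away from $p$ \cite{Ki,MP2}. It is smooth of relative dimension $22$. The period of $Y$ gives a $V$-point with supersingular reduction $x\in\shS(k)$, and $\ID(\tL)$ is the fiber at $x$ of the K3 crystal on $\shS$. Hence the reduction of $\tL$, together with $v$, is a Mukai datum $\sD=(\tN,\tH,v)$. We call it the \textit{datum of $Y$}.

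We record two facts. First, $\IM(\tL)^0\to\tH^0$ is surjective. Indeed, $\IM(\tL)$ is a direct summand of the endomorphism module of the prismatic Dieudonn\'e module of a $p$-divisible group, for which this follows from a normal decomposition. Second, if $\sD$ is primitive, then
\begin{equation}\label{DH}
\ID(\HH^2(Y,\IZ_p(1)))=H.
\end{equation}
For in that case $(v,-):\IM(\tL)\to\Ainf$ is surjective, so its kernel is free and \ref{BKF} applies.

\begin{lemma}\label{prim}
Let $Y$ be the generic fiber of a lifting of a supersingular $X$ satisfying $(*)$. Then the datum of $Y$ is primitive. If $p^2\mid n-1$, then $\HH^2_\cris(X/W)=H$.
\end{lemma}
\begin{proof}
The vector $v$ is primitive away from $p$, and also at $p$ if $p^2\nmid v^2$. Let $p^s$ be the exact power of $p$ in $n-1$, with $s\ge2$, and put $\IM=\IM(\HH^2(Y,\IZ_p(1)))$. By \ref{BKF}, $\IM\otimes W\subset\HH^2_\cris(X/W)$. Both lattices have discriminant $p^s$, so they are equal. By Nakayama's lemma $\IM^\vee/\IM$ is cyclic, hence isomorphic to $\Ainf/p^s$.

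Let $y\in\IM^\vee$ give a generator. The generator $\delta$ of the \'etale discriminant group equals $ty$ for some $t\in W(C^\flat)/p^s$. Comparing norms shows that $t^2$ is a unit of $\Ainf/p^s$. As $p$ is odd, we may take $t\in\Ainf$. By (\ref{cap}), $ty+v/(2n-2)$ lies in $\IM(\tL)$. It pairs to $1$ with $v$, so $v\notin p\tH$. Now apply (\ref{DH}).
\end{proof}

\subsubsection{}\label{Z} From now on $\sD$ is primitive. Let $B^+$ be the quotient of a component of the period domain of $P^\perp$ by a sufficiently small arithmetic group. It has a finite map to $\shS_{\bar K}$. By \ref{complex}, the open subset $B\subset B^+$ where $h$ lies on no wall carries a polarized family $(\sY,h)$ which contains $Y$ and is everywhere a universal deformation. Here and below we replace $h$ by a multiple whenever convenient.

Descend these objects to $K$. Normalize $\shS_V$ in $B^+$, and let $Z$ be the spectrum of the completed local ring at the specialization of $[Y]$. We call $Z$ the \textit{disc} of $(Y,h)$. It is normal, integral, flat over $V$ and of dimension $21$. Let $Z^\circ\subset Z[1/p]$ be the preimage of $B$. By a $\bar K$-point of a scheme such as $Z$ we mean a closed point of its generic fiber, with an embedding of the residue field in $\bar K$.

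\begin{lemma}\label{f}
\begin{enumerate}
\item For $z\in Z^\circ(\bar K)$, the datum of $Y_z$ is identified with $\sD$. The \'etale and de Rham realizations of $N$ in $\HH^2(Y_z)$ are constant, respectively horizontal, in $z$. If $h$ lies on no wall of $\sD$, then $Z^\circ=Z[1/p]$.
\item For each $a\in\tN$ there is an element $f_a$ of the maximal ideal of $\sO(Z)$ such that $a$ is a Hodge class of $\tL(Y_z)$ whenever $f_a(z)=0$.
\item Let $T\subset Z$ be closed and integral, of codimension $c\le9$. The vectors $a$ with $f_a|_T=0$ span a space which contains $P$ and has dimension at most $c+2$. The dimension is at most $c+1$ if $T$ lies in the special fiber.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) All points of $Z[1/p]$ specialize to $x$, and the special quasi-endomorphisms in $P'$ extend over the normal scheme $Z$. This identifies the spaces $\tN_\IQ$ and the lattices $\tH$. The prime-to-$p$ lattices form a local subsystem of a constant system on the connected scheme $Z[1/p]$, so they agree too. Horizontality is a property of the Berthelot--Ogus isomorphism for the Kuga--Satake family. The last claim holds because the Hodge classes at any point of $Z[1/p]$ lie in $\tN$.

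(b) Regard $a\in\tH^{\varphi=1}$ as a special endomorphism of the $p$-divisible group at $x$. The locus where it deforms is cut out by one equation \cite[\S5]{MP2}, and $f_a$ is its pullback to $Z$. Both $v$ and $h$ deform over $Z$. So where $a$ deforms, so does a multiple of its projection to $P^\perp$, which is an endomorphism of the abelian variety. By the Serre--Tate theorem, $a$ is a rational Hodge class at $z$. It is integral away from $p$ by (a), and at $p$ because it acts on the Tate module.

(c) Let $\mu$ be the dimension in question. Let $\bar T$ be the Zariski closure of the image of $T$ in $\shS_V$, with geometric generic point $\eta$. Then $\dim\bar T\ge21-c$. As in (b), there are $\mu$ independent special endomorphisms at $\eta$, two of them from $P'$. If $\eta$ has characteristic zero, Hodge theory gives $20-c\le22-\mu$.

Otherwise $\eta$ is not supersingular, since the supersingular locus has dimension at most $11$ \cite[Thm~C]{HP}. By the Newton--Hodge decomposition, the slope zero part of the K3 crystal at $\eta$ is a self-dual direct summand, and its reduction injects into $\gr^0$. The special endomorphisms form a saturated sublattice of its $\varphi$-invariants. So they span a subspace of dimension at least $\mu$ in $\gr^0$. They are defined over a separable extension of the function field of $\bar T$, so this subspace annihilates the tangent space of $\bar T$ at $\eta$. Thus $21-c\le22-\mu$.
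\end{proof}

\begin{corollary}\label{cut}
Suppose that $h$ lies in a chamber $\sC$, and that $a_1,\dots,a_c\in\tN$ are linearly independent modulo $P$, with $c\le9$. Then there is $z\in Z^\circ(\bar K)$ at which all $a_i$ are Hodge classes. Every Hodge class at $z$ which lies in $\sC$ is ample on $Y_z$.
\end{corollary}
\begin{proof}
A component of $\{f_{a_1}=\dots=f_{a_c}=0\}$ has codimension at most $c$. By \ref{f}(c) it is not in the special fiber. The last claim follows from \ref{complex}, since the walls of $Y_z$ come from walls of $\sD$.
\end{proof}

\begin{definition}
A \textit{marking} of a variety $M/k$ is an isomorphism $N_\IQ\cong\NS(M)_\IQ$. Let $Y$ have datum $\sD$. A \textit{marked model} of $Y$ is a smooth projective model whose special fiber is marked in such a way that Chern classes give the realizations of $N_\IQ$ in $\HH^2(Y,\IA_f^p(1))$ and $\HH^2_\dR(Y)$.
\end{definition}

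The marking is determined by the model. So two marked models of $Y$ on which a common class is ample have isomorphic marked special fibers, by \cite{MM}.

\section{Moduli of Twisted Sheaves}
In this section $\sD$ is any primitive datum and $\sC$ is a chamber.

\subsection{Twisted K3 Surfaces}
\subsubsection{}\label{syn} Let $\sS/V$ be a K3 surface, and put $\IM=\IM(\HH^2(\sS_{\bar K},\IZ_p(1)))$. The complex $\IZ_p(1)$ is the fiber of $\varphi-1$ on the first step of the Nygaard filtration (\cite[Prop.~7.17]{BMS2}, \cite[\S\S7.5, 8.4]{BhL}). That step is the fiber of the map from $\Ainf$-cohomology to $R\Gamma(\sO)$. For a K3 surface it has no odd cohomology, and its twisted $\HH^2$ is $\IM^0$. Therefore
\begin{equation}\label{mu}
\HH^2_{\mathrm{fl}}(\sS_{\sO_C},\mu_{p^s})=\{y\in\IM^0:\varphi y-y\in p^s\IM\}/p^s\IM^0.
\end{equation}
The same formula holds over $k$, with $\HH^2_\cris$ in place of $\IM$. Restriction to the special and generic fibers is base change to $W$ and $W(C^\flat)$. Every class in (\ref{mu}) is defined over a finite extension of $V$, since $R^2\pi_*\mu_{p^s}$ is an algebraic space of finite presentation \cite[Thm~1.2]{Br} with \'etale generic fiber.

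\subsubsection{}\label{S} Let $\Pi$ be a window of $w$. By \ref{gr}, $w$ is nonzero in $\gr^0\tH$. So there is an isotropic $u\in\tH^0$ with $(u,w)=-1$. The hyperbolic plane spanned by $u$ and $w$ splits off both $\tH$ and $\varphi^{-1}\tH$. Hence $H_w=(w^\perp\cap\tH)/Ww$ is a supersingular K3 crystal of rank $22$. As $\varphi-1$ is surjective on $Ww$, we have $H_w^{\varphi=1}=N_w\otimes\IZ_p$.

By the Torelli theorem and the surjectivity of the period map for supersingular K3 surfaces (\cite{Og2}, and \cite[\S5.1]{BL} for $p=3$), there is a unique K3 surface $S$ with $(\NS(S),\HH^2_\cris(S/W))=(N_w,H_w)$ whose ample cone contains $\Pi$. Its Artin invariant is at most $10$, so $N_w/p$ is spanned by vectors of nonzero square. In particular, the vectors $a$ such that $p\nmid a^2$ and $\xi_a\in\Pi$ are Zariski dense in $w^\perp$.

Let $y\in H_w^0$ be the image of $v-ru$. It is well defined modulo $rH_w^0$, and $\varphi y-y=r(u-\varphi u)$ lies in $rH_w$. The same recipe gives $y^p\in N_w\otimes\Zp$, well defined modulo $r$. By (\ref{mu}), these define a class $\beta\in\HH^2_{\mathrm{fl}}(S,\mu_r)$. In the coordinates (\ref{coord}),
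\begin{equation}\label{Bfield}
\tH=e^{-y/r}(W\oplus H_w\oplus W),\qquad \tN\otimes\Zp=e^{-y^p/r}\bigl((\IZ\oplus N_w\oplus\IZ)\otimes\Zp\bigr).
\end{equation}
We define Mukai vectors of twisted sheaves on the $\mu_r$-gerbe $\beta$ by means of $\mathrm{ch}(E)=\mathrm{ch}(E^{\otimes r})^{1/r}$. Signs are chosen so that, if $\beta$ comes from a line bundle $L$, the twisted sheaves are the $F\otimes L^{-1/r}$. The lattices (\ref{Bfield}) are then the twisted Mukai lattices of \cite[\S2]{BY}. They contain the Mukai vector of every twisted sheaf (\cite[\S4.1]{BL}, \cite[\S3]{BY}). So these Mukai vectors lie in $\tN$.

\begin{proposition}\label{lift}
Let $(w,a)$ be admissible, with $\xi_a\in\Pi$.
\begin{enumerate}
\item The triple $(S,\beta,a)$ lifts to some $V$. For every lift, the twisted Mukai lattice of the generic fiber, with the vector $v$, has reduction $\sD$.
\item Every supersingular pair $(\tL,v)$ with reduction $\sD$ in which $w$ and $a$ are Hodge classes comes from such a lift.
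\end{enumerate}
\end{proposition}
\begin{proof}
(a) The moduli stack of such triples is flat over $\IZ$ \cite[Thm~1.1 and its proof]{Br}, so a lift exists. Let $\tilde y\in\IM^0$ represent the $p$-part of the lift of $\beta$, and let $\tL$ be the twisted Mukai lattice. The free module $e^{-\tilde y/r}(\Ainf\oplus\IM\oplus\Ainf)$ has the same base changes to $\Ainf[1/p]$ and $W(C^\flat)$ as $\IM(\tL)$. So it equals $\IM(\tL)$. Tensor with $W$, and use \ref{red} and (\ref{Bfield}).

(b) Put $\Lambda=(w^\perp\cap\tL)/\IZ w$. No Hodge root of $\Lambda$ is orthogonal to $a$, so $\Lambda$ is the cohomology of a K3 surface over $\bar K$ on which $a$ is ample. By \ref{disc} there is $\tilde u\in\IM(\tL)^0$ with $(\tilde u,w)=-1$. So $(w^\perp\cap\IM(\tL))/\Ainf w$ is free, and hence equals $\IM(\Lambda)$. Thus $\Lambda$ has reduction $(N_w,H_w)$.

For $p>2$, a K3 surface with supersingular cohomology and a line bundle of degree prime to $p$ has potentially good reduction \cite[Thm~1.7]{BY}. After flops \cite[\S4]{LM}, we obtain a smooth proper model $\sS$ on which $a$ is nef. By \ref{red} its special fiber has invariants $(N_w,H_w)$. No root of $N_w$ is orthogonal to $a$, so $a$ is ample and the special fiber is $S$.

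The image of $v-r\tilde u$ in $\IM(\Lambda)^0$ defines a class by (\ref{mu}). Together with $y^p$, it gives a lift of $\beta$. Its generic fiber is the class of $v$ in $\Lambda/r$. So the twisted Mukai lattice is $\tL$, by the Betti version of (\ref{Bfield}).
\end{proof}

\subsection{The Varieties $M(\sD,\sC)$}

\begin{lemma}\label{stable}
Let $\xi\in\Pi$ be rational. Every $\mu_\xi$-semistable twisted sheaf $E$ on $S$ with Mukai vector $v$ is $\mu_\xi$-stable and locally free. The set of such sheaves does not depend on $\xi\in\Pi$.
\end{lemma}
\begin{proof}
Filter $E$ with torsion-free stable quotients of slope zero, and let $b_i$ be their Mukai vectors. These lie in the hyperbolic lattice $\xi^\perp\subset\tN$. They satisfy $b_i^2\ge-2$ and $-(b_i,w)>0$. If $b_i^2\ge0$, then $b_i$, $-w$ and $v$ lie in the same closed positive cone, so $(b_i,v)>0$. If $b_i$ is a root, then admissibility applied to $-b_i$ gives $(b_i,v)\ge0$. No $b_i$ is a wall class, so $(b_i,v)\ge n$. Since $\sum(b_i,v)=2n-2$, there is only one quotient.

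The double dual of $E$ is stable, with vector $v+tw$ for some $t\ge0$. From $(v+tw)^2\ge-2$ we get $tr\le n$. As $w\in\xi^\perp$ is not a wall class, $r\ge n$. If $t>0$, then $(v+tw,v)=n-2$, and $v+tw$ is a wall class in $\xi^\perp$. Hence $t=0$.

Finally, if stability changed along a segment in $\Pi$, some sheaf would be strictly semistable at a rational point of it.
\end{proof}

Let $M_\Pi$ be the moduli space of these bundles. A quasi-universal family gives Mukai's homomorphism $\theta:N_\IQ\to\NS(M_\Pi)_\IQ$.

\begin{proposition}\label{moduli}
$M_\Pi$ is a supersingular reduction of $\HKn$-type, $\theta$ is a marking, and $\Pi$ consists of ample classes. For each lift as in \ref{lift}, the relative moduli space is a marked model of the variety defined by the twisted Mukai lattice, the vector $v$ and the ample class $\xi_a$.
\end{proposition}
\begin{proof}
Choose a lift, and a twisted vector bundle $G$ on it. Twisted sheaves are modules over $\mathcal End(G)$. So geometric invariant theory gives a projective moduli space $\sM/V$ of semistable twisted sheaves with vector $v$ and trivial determinant (\cite[Thm~4.7]{Si}, \cite[Thm~1.1]{La}). By \ref{stable} all of them are stable, and the special fiber is $M_\Pi$. For a simple bundle $E$, the trace $\mathrm{Ext}^2(E,E)\to\HH^2(\sO_S)$ is bijective by Serre duality. It takes the obstruction to deforming $E$ to that of $\det E$, which is zero. Thus $\sM$ is smooth over $V$.

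By \cite[Thms~3.16, 3.19]{Yo}, the generic fiber is a nonempty variety of $\HKn$-type, and $\theta$ is a Hodge isometry from $v^\perp$ onto its second cohomology. Markman's lattice is the twisted Mukai lattice \cite[\S3]{BM2}. The quasi-universal family exists over $V$, so $\theta$ commutes with specialization. Hence $\sM$ is a marked model.

It remains to see that a rational class $\xi\in\Pi$ is ample. Let $\gamma$ be the Mukai vector of $G$, and $\chi(m)$ the Hilbert polynomial of $G^\vee\otimes E$ with respect to $\xi$. For $l\gg m\gg0$, the linearization used to construct $M_\Pi$ descends to the ample class
\[
\theta\bigl(\chi(m)\,\gamma e^{-l\xi}-\chi(l)\,\gamma e^{-m\xi}\bigr).
\]
These vectors have negative first coordinate in (\ref{coord}), and their rays converge to that of $\xi$. In particular all classes in $\Pi$ are nef.

Since the sheaves are stable bundles, dualizing embeds $M_\Pi$ in the corresponding moduli space for $-\beta$. This changes $\theta$ by $(\rho,c,s)\mapsto(-\rho,c,-s)$. So there are also ample classes near $\xi$ with positive first coordinate. The nef cone thus contains a neighborhood of $\xi$ in the hyperplane $w^\perp$, and points on both sides of that hyperplane. Hence $\xi$ is in its interior.
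\end{proof}

\subsubsection{}\label{point} Combining \ref{lift}(b), \ref{moduli} and \ref{complex} gives the following. \textit{Let $Y$ have datum $\sD$, and let $(w,a)$ be an admissible pair of Hodge classes such that $\xi_a\in\Pi$ is ample on $Y$. Then $Y$ has a marked model with special fiber $M_\Pi$.}

\begin{proposition}\label{indep}
The marked variety $M(\sD,\sC):=M_\Pi$ is independent of $w$ and $\Pi$. Its ample cone is $\sC$, and its N\'eron--Severi lattice contains $N$.
\end{proposition}
\begin{proof}
Let $\Pi,\Pi'$ be windows of $w,w'$. We first claim that $M_\Pi\cong M_{\Pi'}$ as marked varieties if their ample cones meet inside $\sC$. By \ref{windows}(a),(b) we can insert a third window which meets this intersection. So we may assume that $v,w,w'$ are independent. By \ref{lift}(a) and \ref{moduli}, there is a variety $Y$ with datum $\sD$ and a polarization $h\in\Pi$ outside their span. Choose admissible pairs $(w,a),(w',a')$ for $\Pi,\Pi'$ and a common ample class $h'\in\sC$, such that $v,h,w,w',a,a',h'$ are independent. By \ref{cut}, all of these are Hodge classes on some $Y_z$. By \ref{point}, $Y_z$ has marked models with special fibers $M_\Pi$ and $M_{\Pi'}$. The class $h'$ is ample on both, which proves the claim.

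Two adjacent windows of $w$ share a face of codimension two in $N_\IR$. By \ref{windows}(c), a point of this face lies in a window $\Pi''$ of another vector. The ample cone of $M_{\Pi''}$ is open, so it meets both windows. By the claim, all windows of $w$ give the same marked variety. Given any two windows, choose $w''$ as in \ref{windows}(b) such that $w''^\perp$ meets both ample cones inside $\sC$. Its windows are dense in $\sC\cap w''^\perp$, so the claim gives independence.

The ample cone of $M=M(\sD,\sC)$ is convex and contains all windows. Their union is dense in $\sC$, so it contains $\sC$.

Let $b,b'\in\tN$ be independent modulo $v$. Applying \ref{cut} and \ref{point} with general $h,w,a$, we find a marked model with special fiber $M$ on whose generic fiber $b$ and $b'$ are Hodge classes. Taking $b\in N$ shows that $N\subset\NS(M)$. If the ample cone were larger than $\sC$, it would contain an integral class $b'$ of positive square on the wall of some $b$. Then $b'$ would be ample on that generic fiber, contrary to \ref{complex}.
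\end{proof}

\subsection{Crystalline Cohomology}

\begin{proposition}\label{cris}
Assume that $p\ge5$ or $p^2\nmid n-1$. Then $M=M(\sD,\sC)$ satisfies $(*)$, and $H(M)=H$.
\end{proposition}
\begin{proof}
For $x\in H(M)$, Fujiki's relation shows that $(2n-1)!!\,(x,x)^n$ lies in $W$. The valuation of $(2n-1)!!$ is less than $2n/(p-1)\le n$, so $(x,x)\in W$. Thus $H(M)$ is an integral lattice. If $p^2\nmid n-1$, then $H$ is a maximal integral lattice, and it suffices to prove $H\subset H(M)$.

If $v$ vanishes in $\gr^0\tH$, then $p^2\nmid n-1$ and $H=N\otimes W$, by \ref{gr}. We conclude by \ref{indep}. So assume that $v$ is nonzero in $\gr^0\tH$. We show that $M$ then has a marked model over $W$.

By \cite[\S3]{Og1}, $\tN\otimes\IZ_p=T_1\oplus T_0(p)$ with $T_0,T_1$ self-dual and $T_0$ of rank $2\sigma_0$, and the kernel of $\tN\otimes k\to\tH/p$ has dimension $\sigma_0$. So the kernel of $\tN\otimes k\to\gr^0\tH$ has dimension at most $\sigma_0+1$. It lies in the radical $T_0\otimes k$. One of $T_0,T_1$ has rank at least $12$. That summand is spanned by primitive isotropic vectors, and its image in $\gr^0\tH$ has dimension at least $5$. By \ref{windows}(a),(b), there is thus a vector $w$ which has windows and is independent of $v$ in $\gr^0\tH$.

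If $p\mid r$, it follows that $d\log\beta$, the image of $y$ in $\gr^0H_w=\HH^1(S,\Omega^1)$, is nonzero. The image of $N_w$ spans a space of dimension at least $11$. So there is an admissible pair $(w,a)$ with $c_1(a)$ independent of $d\log\beta$. The deformation space of $(S,\beta,a)$ is cut out by two equations in $21$ variables, whose differentials are the cup products with these two classes \cite[\S\S3--6]{Br}. It is therefore smooth over $W$. If $p\nmid r$, then $\beta$ deforms uniquely, and smoothness follows from $c_1(a)\neq0$. In both cases \ref{moduli} gives a marked model $\sM/W$.

By \cite{FM}, $\dim\HH^i_\dR(M/k)=\dim\HH^i(\sM_{\bar K},\IZ/p)$ for $i\le p-2$. The right side is $0$ for $i=1$ and $23$ for $i=2$. So $\HH^2_\cris(M/W)$ is torsion-free, and so is $\HH^3_\cris(M/W)$ if $p\ge5$. By \ref{BKF} and (\ref{DH}), $H\subset\HH^2_\cris(M/W)$, with equality if $p\ge5$.
\end{proof}

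\section{Proofs of Theorems}

\subsection{Good Reduction}

\begin{proposition}\label{spread}
Let $(Y,h)$ have a primitive datum $\sD$ and disc $Z$. Let $\sC$ be a chamber whose closure contains $h$, and put $M=M(\sD,\sC)$.
\begin{enumerate}
\item There are points $z\in Z^\circ(\bar K)$, $p$-adically as close to $[Y]$ as we wish, such that $(Y_z,h)$ has a smooth formal model with special fiber $(M,h)$.
\item If $h\in\sC$, then $Y$ has a marked model with special fiber $M$.
\end{enumerate}
\end{proposition}
\begin{proof}
As $b_1(M)=0$, the group scheme $\Pic^\tau(M)$ is finite. So after passing to a fixed multiple, numerical classes on $M$ determine line bundles.

\medskip\noindent\textbf{Step 1: a correspondence.} Choose $m\ge1$ points of $M$ such that no nonzero vector field vanishes at all of them, and put $g=2nm$. The deformations of $(M,h)$ with these points are pro-represented by a complete local $V$-algebra $R$. Let $\fM$ be the universal formal family.

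Consider the closed points $t$ of $\Spec R[1/p]$ such that the generic fiber of $\fM_t$ is a $\HKn$-type variety polarized by $h$. They are the closed points of an open subset $U$, over which these fibers form a smooth projective family. To see this, take $j$ such that $jh$ is very ample on all such varieties. Near such a point $t$, the finite $R$-module $\HH^0(\fM,jh)$ is locally free and commutes with base change, by Kodaira vanishing. The loci where its sections fail to generate $jh$, or to separate points and tangent vectors, are defined by proper formal $R$-schemes. So their images in $\Spec R[1/p]$ are closed. Away from these images, the relations among the sections define the required projective family, in which the deformation type is locally constant.

Over the open subset of $\Spec(R\widehat\otimes_V\sO(Z))$ lying above $U$ and $Z^\circ$, let $I$ be the finite scheme of isomorphisms between the two polarized families. Normalize $\Spec(R\widehat\otimes_V\sO(Z))$ in the function fields of the components of $I$. We obtain finitely many spectra $\Gamma$ of complete normal local domains. Each has a dense open subset $\Gamma^\circ$ which is the normalization of a component of $I$.

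On the rigid space attached to $\Gamma^\circ$, the bundle $\HH^2_\dR$ has two horizontal trivializations by $N$. One comes from \ref{f}(a). The other comes from the marking of $M$ and the Berthelot--Ogus isomorphism for $\fM$ \cite[\S3]{Og3}. This rigid space is normal and connected \cite[Lem.~7.3.5]{dJ}, so they differ by a constant. Call $\Gamma$ \textit{relevant} if they agree and $\dim\Gamma\ge21+g$.

\medskip\noindent\textbf{Step 2: a general slice.} Let $E$ be the disjoint union of $Z\smallsetminus Z^\circ$ and all the $\Gamma\smallsetminus\Gamma^\circ$. Call an irreducible closed subset of $Z$, or of some $\Gamma$, \textit{large} if the closure of its image in $Z$ has codimension at most $3$. By \ref{f}(c), the vectors $b$ such that $f_b$ vanishes on a given large subset lie in a subspace of dimension at most $5$.

By \ref{windows}(a),(b), we can choose $w$ with a window such that $f_w$ vanishes on no large component of $E$. By \ref{S}, we can complete it to an admissible pair $(w,a)$ such that $f_a$ vanishes on no large component of $E\cap\{f_w=0\}$. Then:
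\begin{equation}\label{general}
\text{no large component of $\{f_w=f_a=0\}$, in $Z$ or in some $\Gamma$, is contained in $E$.}
\end{equation}
Indeed, such a component has codimension at most $2$, whereas by our choices a large subset of $E\cap\{f_w=f_a=0\}$ has codimension at least $3$.

In particular, there are points $z\in Z^\circ(\bar K)$ with $f_w(z)=f_a(z)=0$. At any such point, $\xi=\xi_a$ is ample on $Y_z$. For $h$ is ample, and the rest of the segment from $h$ to $\xi$ lies in $\sC$. By \ref{point},
\begin{equation}\label{slice}
\text{every such $Y_z$ has a marked model with special fiber $M$, on which $\xi$ is ample.}
\end{equation}
Take one such model $\sM$ and lift the $m$ points. This gives a point $t\in U$, and a point of $I$ over $(t,z)$. Since $\sY$ is a universal deformation at $z$, the completed local ring of $I$ at this point is that of $U$ at $t$.

Every deformation of the pointed polarized variety $Y_z$ over an Artinian $K$-algebra $A$ is induced from this ring. Indeed, it is trivial on the generic fibers of finitely many affine open sets covering $\sM$. Its gluing data and points involve finitely many elements, so they are defined over a finite $V$-subalgebra of $A$, where they give a deformation of $\sM$. Hence the ring has dimension at least $20+g$. So there is a relevant $\Gamma$ through our point. We fix it. The closure $\Delta$ of $\Gamma^\circ\cap\{f_w=f_a=0\}$ in $\Gamma$ is nonempty.

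\medskip\noindent\textbf{Step 3: the closed fiber of $\Delta\to Z$ has dimension at most $g$.} Let $\Delta_1$ be a component of $\Delta$, and replace $\xi$ by a sufficiently divisible multiple. At each $\bar K$-point of $\Delta_1\cap\Gamma^\circ$, the line bundle $\xi$ extends to the smooth formal model $\fM_t$. Since $\Gamma$ is relevant, it specializes to the line bundle $\xi$ on $M$. The deformations of the latter along $\fM_{\Delta_1}$ are pro-represented by a finite $\Delta_1$-scheme, because $\Pic^0(M)$ is finite. This scheme has dense image, so it maps onto $\Delta_1$. Thus $\xi$ extends over a finite integral cover $\Delta'$ of $\Delta_1$. As $\xi$ is ample on $M$, the family over $\Delta'$ is projective.

Embed this family by $\xi$. We obtain a map $\Delta'\to Z\times\mathrm{Hilb}$, where $\mathrm{Hilb}$ parametrizes smooth subvarieties of a projective space. The closure $\Sigma$ of the image is integral and of finite type over $Z$. The condition on a point $(z,Y')$ that $z\in Z^\circ$ and $(Y',\sO(1))\cong(Y_z,\xi)$ holds at the geometric generic point of $\Sigma$. So it holds on a dense open subset. Each closed point of the closed fiber of $\Sigma\to Z$ is the specialization of a $\bar K$-point of this subset. By (\ref{slice}) and \cite{MM}, it represents $(M,\xi)$. That fiber is of finite type over $k$, so the same holds for all its geometric points.

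Now let $F$ be a component of the closed fiber of $\Delta'\to Z$. All geometric fibers of the polarized family over $F$ are isomorphic to $(M,\xi)$. The scheme of such isomorphisms is affine over $F$, and proper by \cite{MM}, hence finite. So the family becomes $M\times F'$ over a finite integral cover $F'$. The line bundle $h$ is constant there, since $F'$ is reduced. Hence the finite map $F'\to\Spec R$ factors through the completion of $M^m$ at the chosen points, and $\dim F\le g$.

\medskip\noindent\textbf{Step 4: connectedness.} We claim that $\{f_w=f_a=0\}=\Delta$ in $\Gamma$. Any other component of this zero locus lies in $E$. Grothendieck's theorem \cite[XIII, Thm~2.1]{SGA2} says that the zero locus of two elements of the maximal ideal of a complete local domain of dimension $D$ is connected in dimension $D-3$. So if there are other components, one of them, say $E'$, meets $\Delta$ in dimension at least $\dim\Gamma-3\ge18+g$. By Step 3, the closure of the image of $E'\cap\Delta$ in $Z$ has dimension at least $18$. Thus $E'$ is large, contrary to (\ref{general}).

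The closed fiber of $\Gamma\to Z$ lies in $\{f_w=f_a=0\}$, so it has dimension at most $g$. Choose $g$ functions on $\Gamma$ which cut this fiber down to the closed point. Their zero locus is finite over $Z$ and has dimension at least $21$. It therefore maps onto $Z$, and $[Y]$ lifts to a $\bar K$-point of $\Gamma$. This point is a $p$-adic limit of $\bar K$-points of the dense open subset $\Gamma^\circ$, which proves (a).

If $h\in\sC$, then $\fM$ is projective, so $U$ is open and closed in $\Spec R[1/p]$. Also $Z^\circ=Z[1/p]$. Hence $\Gamma^\circ=\Gamma[1/p]$, and we obtain a model of $Y$ itself. Its marking is compatible with de Rham realizations because $\Gamma$ is relevant. The two \'etale trivializations agree at the point constructed in Step 2, hence on all of $\Gamma^\circ$. This proves (b).
\end{proof}

\begin{lemma}\label{nef}
Suppose that a $\HKn$-type variety $Y$ has a smooth projective model $\sX$ on which $h$ is ample. Suppose that it also has a smooth proper formal model $\fM$, whose special fiber $M$ is projective and on which $h$ is nef. Then $h$ is ample on $M$.
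\end{lemma}
\begin{proof}
Let $X$ be the special fiber of $\sX$. By Raynaud's theorem an admissible blow-up of $\fM$ maps to the formal completion of $\sX$. So does a dense open formal subscheme of $\fM$, and conversely. Generators of the relative canonical bundles of the two models differ by a constant $c\in K$, and these two maps show that $c$ and $c^{-1}$ are integral. So the maps are \'etale, and induce a birational map $\phi:M\dashrightarrow X$. It is an isomorphism in codimension one, since both canonical bundles are trivial.

Normalize the two extensions of $h$ to agree at the generic point of $M$. A section of $jh$ on $\sX$ is then integral at that point, so it extends to $\fM$. For large $j$ all sections of $jh_X$ lift to $\sX$. Hence $\phi_*h_M=h_X+F$ with an effective $\IQ$-divisor $F$. Since $h_M$ is nef,
\[
\mathrm{vol}(h_X+F)=\mathrm{vol}(h_M)=h_M^{2n}=h_X^{2n}.
\]
If $F\neq0$, the left side is at least $(h_X+\epsilon F)^{2n}>h_X^{2n}$ for small $\epsilon>0$. So $F=0$. By the negativity lemma, the nef classes $h_M$ and $h_X$ have the same pullback to the normalized graph of $\phi$. As $h_X$ is ample, $\phi$ is a morphism. A crepant birational morphism of smooth projective varieties is an isomorphism.
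\end{proof}

\noindent\textit{Proof of Theorem~\ref{good}.} If $h$ lies in a chamber $\sC$, apply \ref{spread}(b), \ref{indep} and \cite{MM}. Conversely, suppose that $(Y,h)$ has a smooth polarized model. For $z$ close to $[Y]$, the variety $Y_z$ has a Hilbert point close to that of $Y$, so it has a smooth polarized model too. Choose $\sC$ with $h$ in its closure, and choose such a $z$ as in \ref{spread}(a). By \ref{indep}, $h$ is nef on $M(\sD,\sC)$. By \ref{nef} it is ample, so $h\in\sC$. \qed

\subsection{Classification and Crystalline Torelli}
\mbox{}\medskip

\noindent\textit{Proof of Theorem~\ref{class}.} The first assertions are \ref{moduli} and \ref{indep}. Let $X$ satisfy $(*)$, and take any lifting. By \ref{prim} its datum $\sD$ is primitive. By Thm~\ref{good}, \ref{spread}(b) and \cite{MM}, the lifting is a marked model with special fiber $M(\sD,\sC)$ for some $\sC$. We have $H(X)=H$ by \ref{cris} if $p^2\nmid n-1$, and by \ref{prim} otherwise. In (b), the same equality and $(*)$ are given by \ref{cris}. In both cases \ref{indep} yields
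\[
N\subset\NS\subset N_\IQ\cap(N\otimes\Zp)\cap H=N.
\]
\qed

\subsubsection{}\label{defglue} The proof shows that each lifting of $X$, with a choice of the sign of $v$, gives a datum $\sD$ with $(N,H)=(\NS(X),H(X))$ and $N\otimes\Zp=\HH^2(X,\Zp(1))$. The \textit{gluing classes} of $X$ are the resulting elements $\delta(\sD)$ of \ref{glue}.

\begin{proposition}\label{unique}
Up to sign, all gluing classes of $X$ have the same prime-to-$p$ part.
\end{proposition}
\begin{proof}
For $n\le3$ the group $\IZ/(2n-2)$ has only one generator up to sign, so let $n\ge4$. For a complex $Y$, Markman identifies $\tL(Y)$ with $Q=\HH^4(Y,\IZ)/\Sym^2\HH^2(Y,\IZ)$, in such a way that $v$ corresponds to $c_2(Y)/2$ \cite[Thm~1.10]{Ma1}. Let $\varepsilon:\HH^2\to Q$ be the resulting embedding. Then $\delta$ is characterized by $\varepsilon(\delta)+c_2/(4n-4)\in Q$. For a moduli space of sheaves, $\pm\varepsilon$ is induced by the Mukai vector of a quasi-universal family \cite[\S1.3]{Ma1}. The same follows for twisted sheaves, by deforming to the untwisted case.

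Take two data of $X$. By \ref{moduli} we may realize them by liftings which are moduli spaces. We get two maps $\varepsilon,\varepsilon'$ from $\NS(X)_\IQ$ to $\HH^4(X,\IA_f^p(2))/\Sym^2$, with algebraic values. It suffices to show that $\varepsilon'=\pm\varepsilon$.

Fix an ample class $h$ and put $\langle x,y\rangle=x\cdot y\cdot h^{2n-4}$. By hard Lefschetz this pairing is nondegenerate on $\HH^4$ and on $\Sym^2\HH^2$. Identify the quotient with the orthogonal complement $Q'$ of $\Sym^2\HH^2$. The values of $\varepsilon$ and $\varepsilon'$ are still algebraic, because $\Sym^2\HH^2$ is spanned by algebraic classes.

The Lie algebra $\mathfrak{so}(\HH^2)$ acts on cohomology, and this action depends only on the cohomology ring \cite[\S4]{LL}. It preserves $Q'$, which is the annihilator of $\Sym^{2n-2}\HH^2$. The maps $\varepsilon,\varepsilon'$ are equivariant, since each is a morphism of Hodge structures for all complex structures and the Weil operators generate $\mathfrak{so}(\HH^2)$. Now $Q'$ is the sum of the standard and the trivial representation. So for each $\ell\neq p$ there is $\lambda_\ell\in\IQ_\ell$ with $\varepsilon'=\lambda_\ell\varepsilon$ in $\ell$-adic cohomology.

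For $x\perp h$, equivariance gives $\langle\varepsilon x,\varepsilon x\rangle=c_n(h,h)^{n-2}(x,x)$, with a constant $c_n$ depending only on the deformation type. It is nonzero, because $\varepsilon(h^\perp)$ is an isotypic component of $Q'$ for $\mathfrak{so}(h^\perp)$. The same formula holds for $\varepsilon'$, so $\lambda_\ell^2=1$. Finally, for nonzero $x\in\NS(X)\cap h^\perp$, the number $\lambda_\ell=\langle\varepsilon x,\varepsilon'x\rangle/\langle\varepsilon x,\varepsilon x\rangle$ is a ratio of intersection numbers. So it does not depend on $\ell$.
\end{proof}

\noindent\textit{Proof of Theorem~\ref{Torelli}.} An isomorphism transports crystalline cohomology and liftings, so (i) and (ii) are necessary.

Conversely, $\psi$ is an isometry, by Fujiki's relation and the positivity of the form on ample classes. Let $\sD,\sD'$ be data of $X,X'$ whose gluing classes correspond under $\psi$. As marked varieties, $X=M(\sD,\sC)$ and $X'=M(\sD',\sC')$, where $\sC,\sC'$ are the ample cones. By (i) and \ref{glue}, $\psi$ extends to an isomorphism $\sD\sto\sD'$. It takes $\sC$ to a chamber which meets $\sC'$, hence to $\sC'$. By \ref{indep}, the marked variety depends only on the datum and the chamber. So $\psi$ is induced by an isomorphism.

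Now assume only (i), and let $\delta,\delta'$ be any gluing classes of $X,X'$. Then $\psi(\delta)$ and $\delta'$ are generators with the same value of the discriminant form. So they differ by at most one sign for each prime divisor of $n-1$. If there is at most one such prime, then $\psi(\delta)=\pm\delta'$ and (ii) holds. If $p\nmid n-1$, then $\disc(H(X))=0$, and the last assertion is \ref{unique}. \qed

\section{Examples and Applications}

\subsection{Varying the Gluing Class and the Chamber}
\subsubsection{}\label{needed} Suppose that $p\nmid n-1$ and that $n-1$ has two distinct prime divisors. Take a datum $\sD$. Change the sign of $\delta(\sD)$ at just one of these primes. By \ref{glue} we obtain a datum $\sD'$ with the same $N$ and $H$, and with $\delta(\sD')\neq\pm\delta(\sD)$. Choose chambers $\sC,\sC'$ for the two data which meet. The identity of $N$ preserves intersection numbers, crystalline cohomology and an ample class. By Thm~\ref{Torelli} it is not induced by an isomorphism between $M(\sD,\sC)$ and $M(\sD',\sC')$.

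\begin{corollary}
For a fixed primitive datum $\sD$, all the varieties $M(\sD,\sC)$ are birational.
\end{corollary}
\begin{proof}
Take general admissible pairs for two chambers. By \ref{cut}, both consist of Hodge classes for some $(\tL,v)$ with reduction $\sD$. By \ref{lift}(b) and \ref{moduli}, the two varieties have liftings whose generic fibers share the pair $(\tL,v)$. These generic fibers are birational \cite[Cor.~9.9]{Ma2}. The special fibers are not ruled, so they are birational too \cite[Thm~1]{MM}.
\end{proof}

\subsection{Motives} The following is proved in \cite{FHL} for $p>2n$, under Yang's conditions on the lift. Thm~\ref{class} allows the same specialization argument to run without these assumptions.

\begin{corollary}
Every supersingular reduction of $\HKn$-type satisfying $(*)$ has a rational Chow motive of Tate type.
\end{corollary}
\begin{proof}
By Thm~\ref{class} and \ref{moduli}, it lifts to a moduli space of twisted sheaves on a lift $\sS$ of a supersingular K3 surface $S$. The motive of the generic fiber is a direct summand of a sum of Tate twists of motives of powers of $\sS_{\bar K}$ \cite[Thm~0.1]{Bu}. This relation specializes, and the motive of $S$ is of Tate type (see \cite[\S1.1]{FHL}).
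\end{proof}

\end{document}
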